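\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}{Claim}
\newtheorem*{problem}{Problem}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Finiteness in Lipschitz geometry]
{On finiteness in the Lipschitz geometry of hypersurfaces and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A single outer bi-Lipschitz class of complex analytic germs may contain germs of infinitely many multiplicities. We show that this never happens among hypersurfaces, whatever their dimension and singular locus: two bi-Lipschitz homeomorphic hypersurface germs have polynomially comparable multiplicities. For isolated complete intersection singularities we show that the outer metric also bounds the Milnor number, and that it determines the ambient bi-Lipschitz type up to finitely many possibilities.
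\end{abstract}

\maketitle

\section{Introduction}

In 1971, O. Zariski \cite{Z} asked whether the embedded topological type of a complex hypersurface germ determines its multiplicity. Counterexamples have now been announced \cite{OAI}, which gives added weight to the metric forms of the question. There are two of them. In the \emph{ambient} form, one germ is carried to the other by a bi-Lipschitz homeomorphism of $(\C^n,0)$. In the \emph{outer} form, the bi-Lipschitz homeomorphism is defined only between the germs, equipped with the Euclidean distance.

The ambient form was proved for $n=3$ by A. Fernandes and J. E. Sampaio \cite{FS16}, and recently for $n=4$ by Sampaio \cite{S26}. As for the outer form, {\it a germ which is bi-Lipschitz homeomorphic to a smooth one is smooth} \cite{BFLS,S16}, a result which rests on a theorem of D. Prill about cones \cite{Pr}. The multiplicity is also an outer invariant of surfaces \cite{BFS} and of Brieskorn--Pham hypersurfaces (see \cite{FMS}). On the other hand, L. Birbrair, A. Fernandes, J. E. Sampaio and M. Verbitsky \cite{BFSV} found bi-Lipschitz homeomorphic threefold germs with different multiplicities. In fact, {\it in each dimension $k\geq 3$ there is a bi-Lipschitz class containing isolated singularities of infinitely many multiplicities} \cite{FJS}.

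The outer metric does not determine the embedding either. W. Neumann and A. Pichon \cite{NP} gave two bi-Lipschitz homeomorphic isolated surface singularities in $\C^3$ with different embedded topological types. For real surfaces, a single outer class may split into infinitely many ambient classes \cite{BG}. These examples lead to the following finiteness problem.

\begin{problem}
Does the outer metric of a complex hypersurface germ determine its multiplicity up to finitely many possibilities? For isolated singularities, does it determine the embedding up to finitely many possibilities?
\end{problem}

For normal surfaces, the topological type already bounds the multiplicity and the polar multiplicity; see A. Belotto da Silva, L. Fantini, A. N\'emethi and A. Pichon \cite{BFNP}. In higher dimension the topological type gives no bound (Example \ref{ex:top}), and we are not aware of an earlier bound coming from the outer metric.

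This paper answers both questions affirmatively in all dimensions. The first result is proved in Section \ref{sec:hyp}. It makes no assumption on the singular loci.

\begin{customthm}{\ref*{thm:hyp}}
Let $(X,0)$ and $(Y,0)$ be germs of reduced complex hypersurfaces in $\C^n$, $n\geq2$. If they are bi-Lipschitz homeomorphic, then
$$m(Y,0)\leq m(X,0)^{(n+2)!}.$$
\end{customthm}

Its proof also gives a case of the ambient conjecture in which the tangent cone may be singular in codimension one (Corollary \ref{cor:zariski}).

Section \ref{sec:icis} deals with isolated complete intersection singularities (ICIS). For an ICIS $X$ of dimension $k$, let $\mu_i(X)$ be the Milnor number of a general $i$-dimensional linear section of $X$, and put
$$\sigma(X)=\mu_{k-1}(X)-\mu_{k-2}(X)+\dots+(-1)^{k-1}\mu_0(X).$$

\begin{customthm}{\ref*{thm:icis}}
Let $(X,0)$ be an ICIS of dimension $k\geq1$. There is a number $M$ such that every ICIS $(Y,0)$ which is bi-Lipschitz homeomorphic to $(X,0)$, of any codimension, satisfies:
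\begin{enumerate}
\item $\sigma(Y)=\sigma(X)$;
\item $m(Y,0)\leq\sigma(X)+2$;
\item $\mu_i(Y)\leq M$ for $0\leq i\leq k$.
\end{enumerate}
Moreover, for each $N$, the germs $(Y,0)\subset(\C^N,0)$ as above fall into finitely many ambient bi-Lipschitz classes. In particular, they have finitely many embedded topological types.
\end{customthm}

The bounds do not depend on the Lipschitz constants, and the homeomorphisms need not be subanalytic. In Theorem \ref{thm:icis}, the multiplicity need not be unique, and finiteness fails if complete intersections are replaced by Gorenstein singularities (Examples \ref{ex:k3} and \ref{ex:gor}). We do not prove the ambient conjecture in general, and we do not treat non-isolated complete intersections of codimension at least two.

Both proofs pass to Hausdorff limits of rescaled germs. The degree of the limit cone is lost under homeomorphisms, but Euler characteristics computed on its projectivization are not (Section \ref{sec:euler}). For the germs considered here, these Euler characteristics bound the degree.

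\section{Preliminaries}

Subsets of $\C^N$ carry the Euclidean distance, and ``bi-Lipschitz'' always refers to it. Analytic sets are reduced and pure dimensional. We write $m(X,x)$ for the multiplicity, $C(X,x)$ for the tangent cone, and $B_r(x)$ for an open ball. A \emph{cone} is an algebraic set $W\subset\C^N$ invariant under $\C^*$, and $\PP W\subset\PP^{N-1}$ is its projectivization.

\begin{definition}
The {\bf vertex} of a cone $W\subset\C^N$ is the linear subspace $L(W)=\{v\in\C^N;\ W+\C v=W\}$.
\end{definition}

\begin{definition}
The {\bf Euler integral} of a constructible function $\alpha\colon V\to\Z$ on a projective variety is $\int_V\alpha\,d\chi=\sum_{a\in\Z}a\,\chi(\alpha^{-1}(a))$.
\end{definition}

The Euler integral is linear in $\alpha$ and satisfies Fubini's formula.

Each irreducible component $X_i$ of $C(X,0)$ has a relative multiplicity $k_X(X_i)\geq1$, and $m(X,0)=\sum_ik_X(X_i)\deg X_i$. The sets $\frac1tX$ converge locally to $C(X,0)$ in the Hausdorff sense as $t\to0^+$.

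\begin{lemma}[\cite{S16}, Theorem 3.2; \cite{FS23}, Theorems 5.1 and 5.3]\label{lem:tangent}
Let $\varphi\colon(X,0)\to(Y,0)$ be a bi-Lipschitz homeomorphism of complex analytic germs. There are a sequence $t_j\to0^+$ and a bi-Lipschitz homeomorphism $\psi\colon C(X,0)\to C(Y,0)$ fixing $0$ such that $\varphi(t_jv_j)/t_j\to\psi(v)$ whenever $v_j\in\frac1{t_j}X$ and $v_j\to v$. The map $\psi$ carries irreducible components onto irreducible components and preserves their relative multiplicities. If $\varphi$ is ambient, then $\psi$ may be taken ambient.
\end{lemma}

\begin{lemma}[\cite{S16}, Theorem 4.2]\label{lem:regular}
A complex analytic germ which is bi-Lipschitz homeomorphic to $(\C^k,0)$ is smooth.
\end{lemma}

\begin{lemma}[\cite{DP}, Theorem 1]\label{lem:cells}
Let $V\subset\PP^r$ be a hypersurface of degree $e$. Then $\PP^r\setminus V$ has the homotopy type of a CW complex of dimension at most $r$ with $\gamma_i\leq(e-1)^i$ cells of dimension $i$. In particular, $|\chi(\PP^r\setminus V)|\leq e^r$.
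\end{lemma}

Indeed, the cited theorem builds $\PP^r\setminus V$ from a general hyperplane section by attaching as many $r$-cells as the degree of the gradient map. This degree is at most $(e-1)^r$ by B\'ezout's theorem, and one continues by induction on $r$.

\begin{lemma}[A'Campo's formula \cite{A}]\label{lem:acampo}
Let $t$ be a holomorphic function on an analytic space $\mathcal X$. Let $\pi\colon Z\to\mathcal X$ be a resolution which is an isomorphism over $\{t\neq0\}$, such that $\operatorname{div}(t\circ\pi)=\sum m_iE_i$ has simple normal crossings. Put $E_i^\circ=E_i\setminus\bigcup_{j\neq i}E_j$. Then the Milnor fibre of $t$ at $z\in t^{-1}(0)$ has Euler characteristic $\sum_im_i\chi(E_i^\circ\cap\pi^{-1}(z))$.
\end{lemma}

Our reference for ICIS is \cite{Lo}; smooth germs are included. The Milnor fibre of an ICIS of dimension $k$ is homotopy equivalent to a bouquet of $\mu$ spheres of dimension $k$. In dimension zero we keep the scheme structure, and $\mu$ is the length minus one. Thus $\mu_0(X)=m(X,0)-1$. A singular ICIS of dimension $k$ can be embedded in $\C^{k+c}$ with $c\geq1$ equations in $\mm^2$, and then $m(X,0)\geq2^c$.

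\begin{lemma}[L\^e--Greuel formula; \cite{Lo}, Chapter 5]\label{lem:LG}
Suppose that $(g_1,\dots,g_p)$ and $(g_1,\dots,g_{p+1})$ both define ICIS in $(\C^N,0)$. The sum of their Milnor numbers is the colength of the ideal generated by $g_1,\dots,g_p$ and the coefficients of $dg_1\wedge\dots\wedge dg_{p+1}$.
\end{lemma}

\section{Cones and invariance of Euler characteristics}\label{sec:euler}

A homeomorphism of cones need not induce a map between their projectivizations. Nevertheless, it preserves Euler integrals. The argument below is the intersection cohomology version of a standard one, which recovers the Betti numbers of a projective manifold from those of a polarizing circle bundle (see \cite[Chapter 7]{BoG}). For hypersurfaces, ambient homeomorphisms and $\alpha=1$, the statement is in \cite{FJS2}.

\begin{theorem}\label{thm:euler}
Let $\psi\colon A\to A'$ be a homeomorphism of cones with $\psi(0)=0$. Let $\alpha$ and $\alpha'$ be $\C^*$-invariant constructible functions on $A\setminus\{0\}$ and $A'\setminus\{0\}$ such that $\alpha'\circ\psi=\alpha$. Then
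$$\int_{\PP A}\alpha\,d\chi=\int_{\PP A'}\alpha'\,d\chi.$$
In particular, $\chi(\PP A)=\chi(\PP A')$.
\end{theorem}
\begin{proof}
For an irreducible cone $W$, consider its rational intersection complex, placed in degree zero at smooth points. Let $\iota_W(x)$ be the Euler characteristic of its stalk at $x\in W\setminus\{0\}$, and extend $\iota_W$ by zero. This function is constructible, $\C^*$-invariant and generically equal to $1$ on $W$.

\begin{claim}\label{cl:ic}
If $W\subset A$ and $W'=\psi(W)$ are irreducible cones of dimension $k\geq1$, then $\iota_{W'}\circ\psi=\iota_W$, and these functions have the same Euler integral.
\end{claim}
\begin{proof}
The intersection complex is a topological invariant \cite{GM}. This gives the first assertion, and also $IH^i(W\setminus\{0\})\cong IH^i(W'\setminus\{0\})$.

Put $b_i=\dim IH^i(\PP W)$, so that $\int\iota_W\,d\chi=\sum(-1)^ib_i$. By the hard Lefschetz theorem \cite{BBD}, multiplication by the hyperplane class is injective on $IH^j(\PP W)$ for $j\leq k-2$. Hence the Gysin sequence of $W\setminus\{0\}\to\PP W$ gives
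$$\dim IH^i(W\setminus\{0\})=b_i-b_{i-2}\qquad(i\leq k-1).$$
These equations and the duality $b_i=b_{2k-2-i}$ determine all the $b_i$. So these numbers are the same for $W$ and $W'$.
\end{proof}

We may assume $\alpha\neq0$. The closures $Z$ of $\{\alpha\neq0\}$ and $Z'$ of $\{\alpha'\neq0\}$ are cones, and $\psi(Z)=Z'$. Let $W_1,\dots,W_s$ be the irreducible components of $Z$ of maximal dimension. By \cite[Lemma A.8]{GL}, the sets $W_i'=\psi(W_i)$ are those of $Z'$. The generic value $a_i$ of $\alpha$ on $W_i$ is the generic value of $\alpha'$ on $W_i'$. The functions $\alpha-\sum a_i\iota_{W_i}$ and $\alpha'-\sum a_i\iota_{W_i'}$ correspond under $\psi$ and have supports of smaller dimension. We conclude by Claim \ref{cl:ic} and induction on $\dim Z$.
\end{proof}

We now apply this to a function which records the topology lost in the limit $\frac1tX\to C(X,0)$.

\begin{corollary}\label{cor:sigma}
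If two ICIS $(X,0)$ and $(Y,0)$ of dimension $k\geq1$ are bi-Lipschitz homeomorphic, then $\sigma(X)=\sigma(Y)$.
\end{corollary}
\begin{proof}
Let $X\subset\C^N$, and let $\mathcal X$ be the closure of $\{(v,t);\ t\neq0,\ tv\in X\}$ in $\C^N\times\C$. For $v\in C(X,0)\setminus\{0\}$, let $\alpha_X(v)$ be the Euler characteristic of the Milnor fibre of $t\colon\mathcal X\to\C$ at $(v,0)$. This fibre is
$$F_X(\varepsilon,t)=\tfrac1tX\cap B_\varepsilon(v),\qquad 0<t\ll\varepsilon\ll1.$$

\begin{claim}\label{cl:integral}
The function $\alpha_X$ is constructible and $\C^*$-invariant, and its Euler integral over $\PP C(X,0)$ is $k+(-1)^{k-1}\sigma(X)$.
\end{claim}
\begin{proof}
Take a resolution $\pi\colon Z\to X$ which is an isomorphism over $X\setminus\{0\}$, such that $\mm\OO_Z=\OO_Z(-\sum m_iE_i)$ with $\bigcup E_i$ a simple normal crossing divisor. It factors through the blow-up of $0$, so $x\mapsto[x]$ extends to a holomorphic map $p\colon Z\to\PP^{N-1}$.

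The map $(v,t)\mapsto((tv,[v]),v_1)$ identifies $\mathcal X\cap\{v_1\neq0\}$ with the product of a chart of the blow-up and $\C^*$, and $t$ becomes $x_1/v_1$. The same holds for the other coordinates. Lemma \ref{lem:acampo} therefore gives
$$\alpha_X(v)=\sum_im_i\chi\big(E_i^\circ\cap p^{-1}([v])\big).$$
This proves the first assertion, and shows that the integral is $\sum m_i\chi(E_i^\circ)$.

Let $H=\{l=0\}$ be a general hyperplane and $D=p^{-1}(\PP H)$. By Bertini's theorem, $D$ is smooth and transverse to all intersections of the $E_i$, and $\operatorname{div}(l\circ\pi)=\sum m_iE_i+D$. The Milnor fibre of $l|_X$ is the Milnor fibre of the ICIS $X\cap H$. By Lemma \ref{lem:acampo} again,
$$\sum_im_i\chi(E_i^\circ)=1+(-1)^{k-1}\mu_{k-1}(X)+\sum_im_i\chi(E_i^\circ\cap D).$$
If $k=1$, the last sum is zero. If $k>1$, then $D\to X\cap H$ is a resolution of the same kind as $\pi$. By induction the integral is $\sum_{i=0}^{k-1}(1+(-1)^i\mu_i(X))$, as claimed.
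\end{proof}

Let $\varphi\colon(X,0)\to(Y,0)$ be $K$-bi-Lipschitz, and take $t_j$ and $\psi$ from Lemma \ref{lem:tangent}.

\begin{claim}\label{cl:stable}
$\alpha_Y\circ\psi=\alpha_X$.
\end{claim}
\begin{proof}
Fix $v\in C(X,0)\setminus\{0\}$, and define $F_Y(\varepsilon,t)$ using the centre $\psi(v)$. Put $\varphi_j(x)=\varphi(t_jx)/t_j$ and $\lambda=2K$. There are points $v_j\in\frac1{t_j}X$ with $v_j\to v$, and then $\varphi_j(v_j)\to\psi(v)$. So, for fixed small $\varepsilon$ and large $j$, we have maps
$$F_X(\varepsilon,t_j)\xrightarrow{\varphi_j}F_Y(\lambda\varepsilon,t_j)\xrightarrow{\varphi_j^{-1}}F_X(\lambda^2\varepsilon,t_j)\xrightarrow{\varphi_j}F_Y(\lambda^3\varepsilon,t_j).$$
The composite of two consecutive maps is an inclusion between two representatives of the same Milnor fibre, hence an isomorphism in homology. Thus the middle map is both surjective and injective in homology.
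\end{proof}

The corollary follows from Claims \ref{cl:integral} and \ref{cl:stable} and Theorem \ref{thm:euler}.
\end{proof}

\section{On the multiplicity of hypersurfaces}\label{sec:hyp}

The complement of a projective hypersurface of large degree may have Euler characteristic zero, as the generic determinant shows. The next lemma says that this forces a point of high multiplicity. Its proof uses the classical description of holomorphic forms on cyclic covers (compare \cite{EV}).

\begin{lemma}\label{lem:large}
Let $V\subset\PP^r$, $r\geq1$, be a reduced hypersurface of degree $e$ whose points all have multiplicity at most $q$. If $e\geq2(2rq)^r$, then
$$(-1)^r\chi(\PP^r\setminus V)\geq e^{r-1}.$$
\end{lemma}
\begin{proof}
Let $h$ be an equation of $V$, $U=\PP^r\setminus V$ and $F=\{h=1\}\subset\C^{r+1}$. The map $F\to U$ is a Galois covering whose group $G$ consists of the $e$-th roots of unity. Put $s=\lceil e/q\rceil-1$, so that $s/e<1/q$. Since $e/q\geq4r$, we have $s-1\geq e/(2q)\geq r$.

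For a homogeneous polynomial $a$ of degree $s-r-1$, let $\omega_a$ be the restriction to $F$ of
$$a\sum_{i=0}^r(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_r.$$
The map $a\mapsto\omega_a$ is injective, and $\zeta^*\omega_a=\zeta^s\omega_a$ for $\zeta\in G$. Over an affine chart of $\PP^r$, the form $\omega_a$ is a branch of $\pm a(z)h(z)^{-s/e}dz_1\wedge\dots\wedge dz_r$. The function $|h|^{-2\theta}$ is integrable near a point where $h$ has order at most $q$, provided $\theta<1/q$ (see \cite[Lemma 8.10]{Ko}). Hence $\omega_a$ is square integrable on $F$, and so it extends holomorphically to a smooth projective compactification of $F$. Such forms inject into $H^r(F,\C)$ by \cite[Corollaire 3.2.13]{De}. Thus one eigenspace of $G$ in $H^r(F,\C)$ has dimension at least $\binom{s-1}r$.

Now lift to the covering the CW complex of Lemma \ref{lem:cells}. Its $r$-cochains form a free $\C[G]$-module of rank $\gamma_r$, so each eigenspace in $H^r(F,\C)$ has dimension at most $\gamma_r$. Therefore
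$$\gamma_r\geq\binom{s-1}r\geq\Big(\frac{s-1}r\Big)^r\geq\Big(\frac e{2rq}\Big)^r\geq2e^{r-1}.$$
Since $\sum_{i<r}\gamma_i\leq\sum_{i<r}(e-1)^i\leq e^{r-1}$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:hyp}
Let $(X,0)$ and $(Y,0)$ be germs of reduced complex hypersurfaces in $\C^n$, $n\geq2$. If they are bi-Lipschitz homeomorphic, then
$$m(Y,0)\leq m(X,0)^{(n+2)!}.$$
\end{theorem}
\begin{proof}
Put $m=m(X,0)$. By Lemma \ref{lem:regular} we may assume $m\geq2$. Define $a_1=0$ and $a_r=n+r(r+1+a_{r-1})$.

\begin{claim}\label{cl:cones}
Let $W,W'\subset\C^n$ be irreducible cones of codimension one, with a bi-Lipschitz homeomorphism $W\to W'$ fixing $0$. If $\deg W\leq m$ and $\operatorname{codim}L(W')\leq r+1$, then $\deg W'\leq m^{a_r}$.
\end{claim}
\begin{proof}
We use induction on $r$. If $r=1$, then $W'$ is defined by an irreducible form in two variables, so it has degree one. Let $r\geq2$. We may assume that $L=L(W')$ has codimension exactly $r+1$. Then $W'$ is the preimage of the cone over a hypersurface $V\subset\PP(\C^n/L)=\PP^r$ of degree $e=\deg W'$.

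We first bound the multiplicities of $V$. Let $h$ be the equation of $W'$ and $y\in W'\setminus L$. Euler's identity reads
$$\partial_yh(y+z)=e\,h(y+z)-\sum_iz_i\,\partial_ih(y+z).$$
The right side has order at least $m(W',y)$ in $z$, so the derivative $\partial_y$ kills the initial form of $h$ at $y$. Hence $C(W',y)$, and each of its irreducible components, is invariant under translation by $L+\C y$. The vertices of these components thus have codimension at most $r$.

The germ $(W',y)$ is bi-Lipschitz homeomorphic to a germ $(W,x)$, and $m(W,x)\leq m$. So the components of $C(W,x)$ have degree at most $m$, and their relative multiplicities have sum at most $m$. Lemma \ref{lem:tangent} and the induction hypothesis give
$$m(W',y)\leq m\cdot m^{a_{r-1}}=:q.$$
Hence all points of $V$ have multiplicity at most $q$.

If $e<2(2rq)^r$, then $2\leq m$ and $2r\leq m^r$ give $e\leq m^{1+r(r+1+a_{r-1})}\leq m^{a_r}$. Otherwise Lemma \ref{lem:large} applies. The set $\PP^{n-1}\setminus\PP W'$ is a vector bundle over $\PP^r\setminus V$. Using Theorem \ref{thm:euler} and Lemma \ref{lem:cells}, we get
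$$e\leq e^{r-1}\leq|\chi(\PP^{n-1}\setminus\PP W')|=|\chi(\PP^{n-1}\setminus\PP W)|\leq m^{n-1}\leq m^{a_r}.$$
This proves the claim.
\end{proof}

Apply Claim \ref{cl:cones}, with $r=n-1$, to the corresponding components of $C(X,0)$ and $C(Y,0)$. By Lemma \ref{lem:tangent}, $m(Y,0)\leq m^{1+a_{n-1}}$. Finally,
$$\frac{a_r}{r!}=\sum_{i=2}^r\frac{n+i(i+1)}{i!}\leq n+7,$$
so $1+a_{n-1}\leq1+(n+7)(n-1)!\leq(n+2)!$.
\end{proof}

For ambient homeomorphisms, Lemma \ref{lem:large} gives equality of multiplicities in the following situation.

\begin{corollary}\label{cor:zariski}
Let $(X,0)\subset(\C^n,0)$ be a reduced hypersurface. Assume that each irreducible component $W$ of $C(X,0)$ is a hyperplane or satisfies $\deg W\geq2(2rq)^r$, where $r+1=\operatorname{codim}L(W)$ and $q$ is the largest multiplicity of $W$ outside $L(W)$. If a bi-Lipschitz homeomorphism of $(\C^n,0)$ maps $X$ onto a complex hypersurface $Y$, then $m(X,0)=m(Y,0)$.
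\end{corollary}
\begin{proof}
Each component satisfies $\chi(\PP^{n-1}\setminus\PP W)\neq0$: this is clear for a hyperplane, and follows from Lemma \ref{lem:large} otherwise. If an irreducible cone of codimension one has this property, then any cone onto which it is mapped by a homeomorphism of $\C^n$ fixing $0$ has the same degree (\cite[proof of Theorem 2.3]{FS16}; see \cite[Section 2]{S26}). Now apply Lemma \ref{lem:tangent}.
\end{proof}

\section{On isolated complete intersection singularities}\label{sec:icis}

We need two lemmas. The first one controls the cancellation in $\sigma$. For hypersurfaces, its first part is due to B. Teissier \cite{T1}, and we follow his method of polar curves \cite{T1,T2}.

\begin{lemma}\label{lem:monotone}
If $(X,0)$ is an ICIS of dimension $k\geq1$, then $\mu_0(X)\leq\mu_1(X)\leq\dots\leq\mu_k(X)$ and $\sigma(X)\geq m(X,0)-2$.
\end{lemma}
\begin{proof}
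We may assume that $X$ is singular, and given in $\C^N$, $N=k+c$, by $f_1,\dots,f_c\in\mm^2$. General linear sections of $X$ are again singular ICIS, so for the first assertion it suffices to prove $\mu_k\geq\mu_{k-1}$.

After a general linear change of the equations, $X'=\{f_1=\dots=f_{c-1}=0\}$ is an ICIS. Put $f=f_c$. For a general linear form $l$, let $\Gamma_l\subset X'$ be the subscheme defined by the coefficients of $df_1\wedge\dots\wedge df_c\wedge dl$. By Lemma \ref{lem:LG},
\begin{equation}\label{eq:polar}
\dim\OO_{\Gamma_l}/(f)=\mu_k+\mu_{k-1},\qquad
\dim\OO_{\Gamma_l}/(l)=\mu(X'\cap\{l=0\})+\mu_{k-1}.
\end{equation}
In particular, the determinantal scheme $\Gamma_l$ has the expected dimension one, so it is Cohen--Macaulay.

\begin{claim}\label{cl:order}
On each branch of $\Gamma_l$ we have $\operatorname{ord}f\geq2\operatorname{ord}l$.
\end{claim}
\begin{proof}
Let $\mathcal G$ be the normalization of the closure of
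$$\{(x,l)\in(X'\setminus X)\times(\C^N)^*;\ l|_{T_xX'}\in\C\,df|_{T_xX'}\}.$$
It has dimension $N+1$, and its subset $\{x=0\}$ is finite over $(\C^N)^*$. Near a point of this subset lying over a general linear form, $\mathcal G$ is smooth and has coordinates $(s,l)$ in which $\{x=0\}=\{s=0\}$, $f=s^p$, and $l(x)$ is $s^q$ times a unit. Write $x=\gamma(s,l)$. The curves $s\mapsto\gamma(s,l)$ obtained in this way cover all branches of $\Gamma_l$.

Let $\partial_\xi$ be the derivative with respect to $l$ in a direction $\xi\in(\C^N)^*$. The vector $\partial_\xi\gamma$ is tangent to $X'$, and $df(\partial_\xi\gamma)=\partial_\xi(s^p)=0$. Hence $l(\partial_\xi\gamma)=0$, and so
$$\xi(\gamma)=\partial_\xi\big(l(\gamma)\big)$$
is divisible by $s^q$. As $\xi$ is arbitrary, $\gamma=O(s^q)$. Since $f\in\mm^2$, we get $p\geq2q$.
\end{proof}

The two lengths in \eqref{eq:polar} are the sums of $\operatorname{ord}f$ and of $\operatorname{ord}l$ over the branches, counted with their multiplicities in $\Gamma_l$. Thus $\mu_k+\mu_{k-1}\geq2\mu_{k-1}$, which proves the first assertion.

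Next, put $m=m(X,0)$. Let $\OO$ be the local ring of a general curve section of $X$, $\widetilde\OO$ its normalization, and $b\leq m$ its number of branches. The space $\widetilde\OO/\mm^2\widetilde\OO$ has dimension $2m$, and the image of $\OO$ in it has dimension at most $\dim\OO/\mm^2=c+2$. So $\delta=\dim\widetilde\OO/\OO\geq2m-c-2$. By \cite[Proposition 1.2.1]{BuG}, $\mu_1=2\delta-b+1\geq3m-2c-3$. Since $m\geq2^c\geq2c$, we obtain
$$\mu_1-\mu_0\geq2m-2c-2\geq m-2.$$
Finally, group the terms of $\sigma$ in consecutive pairs, starting with $\mu_{k-1}-\mu_{k-2}$. All pairs are non-negative. The last group is $\mu_1-\mu_0$ if $k$ is even, and $\mu_0=m-1$ if $k$ is odd. Hence $\sigma\geq m-2$.
\end{proof}

The second lemma gives a scale, common to the whole bi-Lipschitz class, below which two different sheets of a germ cannot approach each other.

\begin{lemma}\label{lem:secant}
Let $(X,0)$ be an ICIS of dimension $k\geq1$. There is a positive integer $\kappa$ with the following property. Let $(Y,0)$ be an ICIS which is bi-Lipschitz homeomorphic to $(X,0)$, and let $y_j,y_j'\in Y$ satisfy $y_j\to0$ and $0<\|y_j-y_j'\|\leq\|y_j\|^\kappa$. Then the angle between $y_j-y_j'$ and $T_{y_j}Y$ tends to zero.
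\end{lemma}
\begin{proof}
Write $X=F^{-1}(0)$, with $DF(x)$ surjective for $x\in X\setminus\{0\}$. By the \L ojasiewicz inequality, there is an integer $\tau\geq1$ such that the least singular value of $DF(x)$ is at least $\|x\|^\tau$ for small $x\in X$. We take $\kappa=\tau+2$.

It suffices to prove the conclusion along a subsequence, and we pass to subsequences without further notice. Let $\varphi\colon(X,0)\to(Y,0)$ be $K$-bi-Lipschitz, and put
$$x_j=\varphi^{-1}(y_j),\quad\rho_j=\|x_j\|^{\tau+1},\quad X_j=\tfrac1{\rho_j}(X-x_j),\quad Y_j=\tfrac1{\rho_j}(Y-y_j).$$
Write $DF(x_j)=S_jR_j$, where $R_j$ has orthonormal rows and $\|S_j^{-1}\|\leq\|x_j\|^{-\tau}$. We may assume $R_j\to R$. The set $X_j$ is defined by the map
$$\rho_j^{-1}S_j^{-1}F(x_j+\rho_jv)=R_jv+O(\|x_j\|\,\|v\|^2).$$
Hence, on bounded sets, $X_j$ is the graph over $T=\ker R$ of a map which tends to zero in the $C^1$ sense. Let $D\subset T$ be the closed ball of radius $4K$. Composing the graph parametrization with the rescaled map $\varphi$, we get $2K$-bi-Lipschitz embeddings $h_j\colon D\to Y_j$ such that $h_j(0)=0$ and $h_j(D)\supset Y_j\cap B_1(0)$. By the Arzel\`a--Ascoli theorem, they converge uniformly to a $2K$-bi-Lipschitz embedding $h$.

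The analytic sets $Y_j\cap B_1(0)$ have bounded volume and converge to $Z=h(D)\cap B_1(0)$. By Bishop's theorem \cite{Bi}, such a limit is analytic of pure dimension $k$. By Lemma \ref{lem:regular}, $Z$ is smooth at $0$. Choose linear coordinates $(u,w)$ with $T_0Z=\{w=0\}$, and a small product of balls $\Delta\times\Delta'$, such that $Z\cap(\overline\Delta\times\overline{\Delta'})$ is the graph of a holomorphic map $\overline\Delta\to\frac12\Delta'$. For large $j$, the projection
$$u\colon Y_j\cap(\Delta\times\Delta')\to\Delta$$
is proper, hence a branched covering of some degree $d_j$.

\begin{claim}\label{cl:degree}
$d_j=1$ for large $j$.
\end{claim}
\begin{proof}
Since $\rho_j/\|y_j\|\to0$, the set $h_j(D)$ lies in the smooth part of $Y_j$. As the interior of $D$ is connected, $h_j$ either preserves or reverses the orientation everywhere on it. Fix a small ball $B\subset T$ centred at $0$ with $h(\overline B)\subset\Delta\times\Delta'$. The points $v\in D$ with $h_j(v)\in\{0\}\times\Delta'$ tend to $0$, so they lie in $B$ for large $j$. Thus $d_j$ is the absolute value of the Brouwer degree of $u\circ h_j|_B$ over $0$. For large $j$ this is the degree of $u\circ h|_B$, which is $\pm1$ because $u\circ h$ is injective on $\overline B$.
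\end{proof}

So $Y_j\cap(\Delta\times\Delta')$ is the graph of a holomorphic map $\Delta\to\Delta'$. These maps converge locally uniformly to the one defining $Z$, and therefore so do their derivatives. The points $(y_j'-y_j)/\rho_j\in Y_j$ tend to $0$. It follows that their angle with $T_0Z$ tends to zero. Since also $T_{y_j}Y=T_0Y_j\to T_0Z$, the lemma is proved.
\end{proof}

\begin{theorem}\label{thm:icis}
Let $(X,0)$ be an ICIS of dimension $k\geq1$. There is a number $M$ such that every ICIS $(Y,0)$ which is bi-Lipschitz homeomorphic to $(X,0)$, of any codimension, satisfies:
\begin{enumerate}
\item $\sigma(Y)=\sigma(X)$;
\item $m(Y,0)\leq\sigma(X)+2$;
\item $\mu_i(Y)\leq M$ for $0\leq i\leq k$.
\end{enumerate}
Moreover, for each $N$, the germs $(Y,0)\subset(\C^N,0)$ as above fall into finitely many ambient bi-Lipschitz classes. In particular, they have finitely many embedded topological types.
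\end{theorem}
\begin{proof}
Item (1) is Corollary \ref{cor:sigma}, and (2) follows from (1) and Lemma \ref{lem:monotone}.

To prove (3), we may assume that $Y$ is singular. Since analytic isomorphisms of germs are bi-Lipschitz, we may also assume that $Y\subset\C^{k+c}$ is given by $f_1,\dots,f_c\in\mm^2$. Put $e=m(Y,0)$, take $\kappa$ from Lemma \ref{lem:secant}, and let
$$A=c(e-1)\kappa,\qquad\Omega=df_1\wedge\dots\wedge df_c.$$
As $2^c\leq e\leq\sigma(X)+2$, the number $A$ is bounded in terms of $X$.

\begin{claim}\label{cl:loj}
There is $C>0$ such that $\|\Omega(y)\|\geq C\|y\|^A$ for all small $y\in Y$.
\end{claim}
\begin{proof}
Suppose that $y_j\to0$ in $Y\setminus\{0\}$ and $\|\Omega(y_j)\|/\|y_j\|^A\to0$. We may assume that $T_{y_j}Y$ converges to a plane $T$. Choose a linear projection $u\colon\C^{k+c}\to\C^k$ whose kernel meets $T\cup C(Y,0)$ only at $0$. Near $0$, the map $u|_Y$ is a branched covering of degree $e$, and it is unramified at $y_j$ for large $j$. Let $y_j,y_{j,2},\dots,y_{j,e}$ be the points of its fibre through $y_j$, repeated with multiplicity.

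The non-zero vectors $y_j-y_{j,a}$ lie in $\ker u$, so their angles with $T_{y_j}Y$ are bounded away from zero. By Lemma \ref{lem:secant}, $\|y_j-y_{j,a}\|\geq\|y_j\|^\kappa$ for large $j$. We may assume that the directions of these $e-1$ vectors converge. Complete $u$ to linear coordinates $(u,z_1,\dots,z_c)$ such that no $z_i$ vanishes on any of the limit directions. Then, for some $C_1>0$ and large $j$,
$$|z_i(y_j)-z_i(y_{j,a})|\geq C_1\|y_j\|^\kappa.$$

Consider the Weierstrass polynomials
$$P_i(u,z_i)=\prod_{y\in Y,\ u(y)=u}\big(z_i-z_i(y)\big),\qquad1\leq i\leq c,$$
the product being taken with multiplicities. They are holomorphic and vanish on $Y$. The ideal $(f_1,\dots,f_c)$ is radical, so it contains them. Hence, along $Y$, the form $dP_1\wedge\dots\wedge dP_c$ is a holomorphic multiple of $\Omega$. The coefficient of $dz_1\wedge\dots\wedge dz_c$ in this form at $y_j$ is
$$\prod_{i=1}^c\prod_{a=2}^e\big(z_i(y_j)-z_i(y_{j,a})\big),$$
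whose absolute value is at least $C_1^{c(e-1)}\|y_j\|^A$. This is a contradiction.
\end{proof}

Let $l$ be a general linear form, and let $J\subset\OO_{Y,0}$ be generated by the coefficients of $\Omega\wedge dl$. The limits at $0$ of hyperplanes tangent to $Y$ form a proper algebraic subset of the dual projective space. So the norm of $l|_{T_yY}$ is bounded away from zero near $0$, and Claim \ref{cl:loj} gives
$$\|(\Omega\wedge dl)(y)\|=\|\Omega(y)\|\cdot\|l|_{T_yY}\|\geq C_2\|y\|^A.$$
By \cite{LT}, this inequality implies that $\mm^A$ is contained in the integral closure of $J$. Thus the Samuel multiplicity of $J$ is at most that of $\mm^A$, which is $A^ke$. In a Cohen--Macaulay local ring, the colength of an $\mm$-primary ideal is at most its multiplicity. By Lemma \ref{lem:LG},
$$\mu_k(Y)+\mu_{k-1}(Y)=\dim\OO_{Y,0}/J\leq A^ke=:s.$$
Together with Lemma \ref{lem:monotone}, this proves (3).

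For the last assertion, write $\OO=\OO_{\C^{k+c},0}$, $f=(f_1,\dots,f_c)$ and $I=(f_1,\dots,f_c)\OO$. By the last inequality, $I$ and the maximal minors of $Df$ generate an ideal containing $\mm^s$. By Cramer's rule,
$$\mm^{s+2}\OO^c\subset\mm^2Df(\OO^{k+c})+\mm I\OO^c.$$
This inclusion implies that $f$ is contact equivalent to its Taylor polynomial of degree $s+1$ (see \cite[Theorem 1.2]{W}). An embedding of $Y$ in $\C^N$ differs from the minimal one by linear equations and an analytic change of coordinates. Hence every germ $Y\subset\C^N$ in the statement is, after such a change, the zero set of $N-k$ polynomials whose degrees are bounded in terms of $X$. The germs at $0$ of such zero sets fall into finitely many ambient bi-Lipschitz classes, by the theorem on Lipschitz stratifications \cite{Mo,Pa}.
\end{proof}

We close with examples on the hypotheses. The first two use the method of \cite{BFSV}. To begin with, item (2) of Theorem \ref{thm:icis} cannot be replaced by equality of multiplicities.

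\begin{example}\label{ex:k3}
Let $S$ be a K3 surface embedded by a primitive very ample class. The link of the cone over $S$ is a simply connected spin $5$-manifold with $H_2\cong\Z^{21}$. By Smale's classification \cite{Sm}, it is diffeomorphic to the connected sum of $21$ copies of $S^2\times S^3$. A diffeomorphism of links extends radially to a bi-Lipschitz homeomorphism, so all these cones are bi-Lipschitz homeomorphic. The complete intersections of types $(4)$, $(2,3)$ and $(2,2,2)$ give ICIS of multiplicities $4$, $6$ and $8$. Their triples $(\mu_0,\mu_1,\mu_2)$ are $(3,9,27)$, $(5,13,29)$ and $(7,17,31)$, and $\sigma=21$ in each case.
\end{example}

Next, the assumption on $Y$ cannot be dropped from either theorem.

\begin{example}\label{ex:gor}
For every $g\geq3$ there is a projectively normal K3 surface of degree $2g-2$ in $\PP^g$ with primitive hyperplane class. The cones over these surfaces are isolated Gorenstein singularities of unbounded multiplicity. By Example \ref{ex:k3}, all of them are bi-Lipschitz homeomorphic to a quartic cone in $\C^4$.
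\end{example}

Finally, neither theorem holds for arbitrary homeomorphisms, or for the inner distance.

\begin{example}\label{ex:top}
If $n\geq4$ and $a_1,\dots,a_n\geq2$ are pairwise coprime, the germ $\{x_1^{a_1}+\dots+x_n^{a_n}=0\}$ is homeomorphic to $(\C^{n-1},0)$ (see \cite{Br}), while its multiplicity $\min a_i$ can be arbitrarily large. The plane curves $\{y^p=x^{p+1}\}$ have multiplicity $p$, and all of them are bi-Lipschitz homeomorphic to $(\C,0)$ for the inner distance.
\end{example}

\end{document}
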